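\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\e{\varepsilon}
\def\E{{\mathbb E}}
\def\bbP{{\mathbb P}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Sampling discretization of maxima of linear forms and the sample complexity of dense constraint satisfaction problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first prove two general bounds for the error of sampling discretization of maxima of linear forms. The main one is obtained by chaining in the convex hull of a bounded dictionary. We then apply them to dense constraint satisfaction problems. We show that $O(\e^{-2})$ random variables determine the value of such a problem, for instance the maximum cut of a graph, with additive error $\e$. This improves the classical bound $O(\e^{-4})$ and is optimal. For arity $r$ and alphabet size $q$ the required number of variables is $r^{5/2}\e^{-2}\log^2q$, up to a factor $\log(qr/\e)/\log q$. We also show that the query complexity of estimating the maximum cut is $\e^{-4+o(1)}$.
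\end{abstract}

{\it Keywords and phrases}: Sampling discretization, Chaining, Entropy, Maximum cut, Property testing.

{\it MSC classification:} Primary 68W20; Secondary 60E15, 41A46, 68Q87.

\section{Introduction}
\label{I}

Sampling discretization asks how many points can replace a measure without much change in a given family of integrals; see the survey \cite{DKT}. Here we bring its methods to a basic question about sublinear algorithms: how large a random part of an optimization problem must be inspected to learn its optimal value? This question has been studied in \cite{GGR}, \cite{FK}, \cite{AFKK}, \cite{RV}, \cite{MS}, \cite{BHHS}, \cite{AIM}, among other papers.

Let $r,q\ge2$ be integers and $[q]:=\{1,\dots,q\}$. An {\it instance} $\Gamma$ of a constraint satisfaction problem consists of a finite set $\Omega$ of variables and of a function $W_{\mathbf v}\colon[q]^r\to[0,1]$ for every ordered $r$-tuple $\mathbf v$ of distinct variables. For $S\subset\Omega$, $|S|\ge r$, set
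$$
\val(\Gamma,S):=\max_{x\in[q]^S}\ \operatorname*{Ave}_{\mathbf v}\,W_{\mathbf v}(x_{v_1},\dots,x_{v_r}),
$$
where the average is over the $r$-tuples of distinct elements of $S$. The maximum cut problem is the case $r=q=2$ in which $W_{(u,v)}(x,x')$ indicates that $uv$ is an edge and $x\ne x'$. Our subject is the worst-case error
$$
er_m(r,q):=\sup_{\Gamma}\bigl(\E\val(\Gamma,S)-\val(\Gamma,\Omega)\bigr),\qquad m\ge r,
$$
where $S$ is a uniformly random $m$-element subset of $\Omega$. The {\it sample complexity} $m(r,q,\e)$ is the least $m$ with $er_m(r,q)\le\e$.

By restricting an optimal assignment to a random subset, one sees that $\E\val(\Gamma,S)$ does not increase with $m$. In particular, the difference above is nonnegative. Moreover, $\val(\Gamma,S)$ is concentrated around its mean at the scale $rm^{-1/2}$ (Lemma \ref{perm}). Thus $er_m$ governs the accuracy of $\val(\Gamma,S)$ as an estimate of $\val(\Gamma,\Omega)$.

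Goldreich, Goldwasser and Ron \cite{GGR} discovered that for the maximum cut a sample of size polynomial in $1/\e$ is enough. Alon, Fernandez de la Vega, Kannan and Karpinski \cite{AFKK} obtained the following bound.

\begin{Theorem}[\cite{AFKK}]\label{old}
For $\e\in(0,1/2)$ one has $m(r,2,\e)\le C(r)\e^{-4}\log(1/\e)$.
\end{Theorem}

The logarithm was removed by Rudelson and Vershynin \cite{RV} (for $r=2$) and by Mathieu and Schudy \cite{MS}. The standard lower bound has order $\e^{-2}$. To our knowledge, the gap between the exponents $2$ and $4$ has remained open, even for the maximum cut. Our main result closes it.

\begin{Theorem}\label{main}
There are absolute constants $c,C>0$ such that for all $r,q\ge2$ and $m\ge r$
\begin{align}
er_m(r,q)&\le Cr^{3/2}\Bigl(\frac{q\log q}{m}\Bigr)^{1/2},\label{up1}\\
er_m(r,q)&\le Cr^{5/4}\Bigl(\frac{\log q\,\log(qm)}{m}\Bigr)^{1/2},\label{up2}\\
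er_m(r,q)&\ge c\min\Bigl\{1,\ \frac{r^{5/4}\log q}{m^{1/2}}\Bigr\}.\label{low}
\end{align}
\end{Theorem}

Solving these inequalities for $m$, we get the following.

\begin{Corollary}\label{cor}
For all $r,q\ge2$ and $0<\e<c$,
$$
c\,\frac{r^{5/2}\log^2q}{\e^{2}}\le m(r,q,\e)\le C\,\frac{r^{5/2}\log q}{\e^{2}}\min\bigl\{q\sqrt r,\ \log(qr/\e)\bigr\}.
$$
\end{Corollary}

Hence $m(r,q,\e)\asymp\e^{-2}$ for fixed $r$ and $q$. If $q$ is at least a fixed positive power of $r/\e$, the order is determined in all three parameters. In the remaining range the two bounds differ by at most a factor of order $\log(qr/\e)/\log q$, which we have not been able to remove. Sample sizes of the form $\e^{-O(1)}\log q$ have been stated in the literature (see \cite{BHHS} and \cite{AIM}). The lower bound shows that the logarithm has to be squared when $q$ grows.

An algorithm need not read all constraints inside the sample, and it may choose what to read adaptively. Our next theorem finds the exponent of $\e$ in this model too. A {\it query} reveals one function $W_{\mathbf v}$.

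\begin{Theorem}\label{query}
Let $0<\e\le1/10$. The number $\val(\Gamma,\Omega)$ can be estimated with error at most $\e$, with probability at least $2/3$, from $C(r,q)\e^{-4}$ non-adaptive queries. For the maximum cut in sufficiently large graphs, every non-adaptive algorithm with this guarantee needs at least $c\e^{-4}$ queries, and every adaptive one needs at least
$$
\e^{-4}\exp\bigl(-C\sqrt{\log(1/\e)}\bigr).
$$
\end{Theorem}

The bound \eqref{up1} extends to several objectives at once. To state this, we pass to independent sample points.

\begin{Definition}\label{kernel}
Let $\mu$ be a probability measure with full support on a finite set $\Omega$, and let $\cZ:=\Omega\times[q]$. A {\it kernel} is a function $W\colon\cZ^r\to[0,1]$. A {\it strategy} is a probability measure on $\cZ$ with marginal $\mu$ on $\Omega$. The set of strategies is denoted by $\cS(\mu)$. For a probability measure $\nu$ on $\cZ$ put
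$$
Q_W(\nu):=\int W\,d\nu^{\otimes r}.
$$
For $\xi\in\Omega^m$ and $x\in[q]^m$, let $Q_W(\xi,x)$ be the average of the numbers $W((\xi^{i_1},x_{i_1}),\dots,(\xi^{i_r},x_{i_r}))$ over the $r$-tuples of distinct indices.
\end{Definition}

\begin{Theorem}\label{many}
Let $W_1,\dots,W_M$ be kernels and let $\xi^1,\dots,\xi^m$, $m\ge r$, be independent points with distribution $\mu$. Then
$$
\E\max_{x\in[q]^m}\ \min_{\nu\in\cS(\mu)}\ \max_{j\le M}\bigl|Q_{W_j}(\xi,x)-Q_{W_j}(\nu)\bigr|
\le Cr\Bigl(\frac{q(r\log q+\log M)}{m}\Bigr)^{1/2}.
$$
\end{Theorem}

For example, take $C\e^{-2}q\log q$ random vertices of a graph. With probability at least $0.9$, every partition of the sample into $q$ classes has the same class proportions and edge densities, up to $\e$, as some fractional partition of the graph. This covers problems with global constraints, such as bisection.

Our approach comes from the paper of Kosov and Temlyakov \cite{KT} on universal discretization of $L_p$ norms. They embed the functions of interest in the convex hull of a bounded dictionary, estimate the entropy of this hull on the sample, and run a chaining argument for its nonlinear image. They also discretize in two stages. In our problem the dictionary is formed by the sections of the kernel, and the nonlinearity is the maximum over the labels. An element of the hull is approximated within $\e$ by $\e^{-2}$ terms, so a union bound over a single net costs $\e^{-2}\cdot\e^{-2}$ points. Chaining removes one of these factors.

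Two further steps are needed. First, the relevant elements of the hull are built from the sample itself. A preliminary smoothing replaces them by measures of bounded relative entropy. Second, Dudley's entropy sum loses logarithms. We bound both the entropies and the approximation errors by sums that telescope over the scales. For bounded alphabets a Gaussian comparison removes the last logarithm.

The general discretization bounds are proved in Section \ref{gub}. Section \ref{csp} contains the proofs of Theorems \ref{main}--\ref{many}.

\section{Bounds for the discretization error of maxima of linear forms}
\label{gub}

\subsection{Preliminaries}

The letters $c,C$ denote positive absolute constants, and logarithms are natural unless a base is shown. We write $\kappa(f)$ for $\int f\,d\kappa$. Apart from Gaussian variables, all random objects take finitely many values.

We denote relative entropy by $D(\cdot\|\cdot)$, Shannon entropy by $\Ent$, and mutual information by $I(\cdot\,;\cdot)$. We freely use the chain rule, convexity and data processing; see \cite{CT}. We also use the standard facts
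\begin{equation}\label{pinsker}
\|P-P'\|_1^2\le2D(P\|P'),\qquad H^2(P,P'):=\sum\bigl(\sqrt P-\sqrt{P'}\bigr)^2\le D(P\|P'),
\end{equation}
\begin{equation}\label{gibbs}
\max_\kappa\bigl(\kappa(f)-D(\kappa\|\rho)\bigr)=\log\rho(e^f).
\end{equation}
Let $\eta=(\eta_1,\dots,\eta_n)$ be independent symmetric signs and let $U$ be any random variable. Then $\sum_iI(\eta_i;U)\le I(\eta;U)$, so \eqref{pinsker} gives
\begin{equation}\label{signs}
\sum_{i=1}^n\E\bigl(\E[\eta_i\mid U]\bigr)^2\le2I(\eta;U).
\end{equation}

The first lemma is the Sudakov--Fernique inequality with shifts.

\begin{Lemma}[see \cite{Vi}]\label{SF}
Let $(X_s)$ and $(X'_s)$ be finite centered Gaussian families with $\E(X_s-X_t)^2\le\E(X'_s-X'_t)^2$ for all $s,t$. Then $\E\max_s(X_s+c_s)\le\E\max_s(X'_s+c_s)$ for arbitrary real numbers $c_s$.
\end{Lemma}

The second one is Maurey's application of Azuma's inequality to permutations.

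\begin{Lemma}[see \cite{Ma}]\label{perm}
Suppose that a function $f$ of a uniformly random permutation changes by at most $b$ under each transposition and depends only on the first $m$ values of the permutation. Then $\bbP(|f-\E f|\ge ub\sqrt m)\le2e^{-cu^2}$ for $u>0$.
\end{Lemma}

The following setting is fixed for the rest of the section. Let $\cY$ be a finite set with a probability measure $\rho$ of full support, and let
$$
w_{v,x}\colon\cY\to[-1,1],\qquad v\in\Omega,\ x\in[q].
$$
For a probability measure $\kappa$ on $\cY$ define
$$
h_\kappa(v):=\max_{x\in[q]}\kappa(w_{v,x}),\qquad
a_\kappa(v):=\min\bigl\{\kappa(|w_{v,x}|)\colon\kappa(w_{v,x})=h_\kappa(v)\bigr\}.
$$
Thus $|h_\kappa|\le a_\kappa\le1$. Let $V_1,\dots,V_n$ be independent points with distribution $\mu$, and let $\mu_n:=\frac1n\sum_i\delta_{V_i}$. We estimate $\E(\mu_n-\mu)(h_\kappa)$ for a random measure $\kappa$ that may depend on the points in an arbitrary way.

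\subsection{The first general bound: small alphabets}

The next theorem is a penalized form of the vector contraction argument; compare \cite{BM}, \cite{Mau}.

\begin{Theorem}\label{G1}
If $\E D(\kappa\|\rho)\le L$ with $L>0$, then
$$
\E(\mu_n-\mu)(h_\kappa)\le4(qL/n)^{1/2}.
$$
\end{Theorem}

\begin{proof}
Let $\lambda>0$. The maxima below are over the possible values $k$ of $\kappa$. By symmetrization,
\begin{align*}
\E(\mu_n-\mu)(h_\kappa)&\le2\lambda L+\E\max_k\bigl[(\mu_n-\mu)(h_k)-2\lambda D(k\|\rho)\bigr]\\
&\le2\lambda L+2\E\max_k\Bigl[\frac1n\sum_i\eta_ih_k(V_i)-\lambda D(k\|\rho)\Bigr].
\end{align*}
Fix the points. By Jensen's inequality, the last expectation does not decrease when each $\eta_i$ is replaced by $\sqrt{\pi/2}\,\gamma_i$, with independent standard Gaussian $\gamma_i$. We have
$$
|h_k(v)-h_{k'}(v)|^2\le\sum_x|k(w_{v,x})-k'(w_{v,x})|^2.
$$
So Lemma \ref{SF} and \eqref{gibbs} bound this expectation by
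$$
\lambda\,\E\log\rho\Bigl(\exp\Bigl(\frac{\sqrt{\pi/2}}{n\lambda}\sum_{i,x}\gamma_{i,x}w_{V_i,x}\Bigr)\Bigr)\le\frac{\pi q}{4n\lambda}\le\frac q{n\lambda},
$$
where we used Jensen's inequality again. Take $\lambda=(q/(nL))^{1/2}$.
\end{proof}

\subsection{The second general bound: large alphabets}

\begin{Theorem}\label{G2}
Let $L\ge1$ and $\alpha\ge1/n$. If $\E D(\kappa\|\rho)\le L$ and $\E(\mu_n+\mu)(a_\kappa^2)\le\alpha^2$, then
$$
\E(\mu_n-\mu)(h_\kappa)\le C\Bigl(\frac{\alpha L\log(qn)}{n}\Bigr)^{1/2}.
$$
\end{Theorem}

The proof rests on two lemmas. In both, $Y_1,Y_2,\dots$ are conditionally independent with distribution $\kappa$ given $\kappa$, and $\cF_t$ is generated by $Y_{\le t}:=(Y_1,\dots,Y_t)$. As in Maurey's empirical method \cite{Pi}, these samples provide the sparse approximants of an element of the convex hull.

The first lemma is the chaining step. Chaining with mutual information in place of covering numbers goes back to \cite{AAV}. The principle that one budget should serve all scales appears in Talagrand's ellipsoid theorem \cite{Tal} and, for relative entropy, in \cite{BIK}.

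\begin{Lemma}\label{chain}
Let $\kappa$ be jointly distributed with independent symmetric signs $\eta_1,\dots,\eta_n$, and let $\E D(\kappa\|\rho)\le L$. For a function $F=F(\kappa)$ with values in $\mathbb R^n$ put
$$
d_t^2:=\frac1n\sum_{i=1}^n\E\Var(F_i\mid\cF_t),\qquad B:=\sum_{t=0}^{n-1}d_t^2.
$$
Then $\frac1n\E\langle\eta,F\rangle\le C\bigl((L+1)B/n\bigr)^{1/2}$.
\end{Lemma}

\begin{proof}
For a random vector $G$ write $\|G\|^2:=\frac1n\sum_i\E G_i^2$. Set
$$
I_t:=I(\kappa;Y_{\le t}),\qquad f_t(y):=\E[F\mid Y_{\le t}=y].
$$
Then $I_1=\E D(\kappa\|\E\kappa)\le L$, and the numbers $d_t=\|F-f_t(Y_{\le t})\|$ do not increase. Choose $J$ with $2^J\le n<2^{J+1}$.

For $t=t_j:=2^j$, $0\le j\le J$, we construct a Markov chain
$$
\kappa\ \to\ Y'\ \to\ \kappa'\ \to\ U_j.
$$
Here $Y'$ consists of $t$ independent samples from $\kappa$. The measure $\kappa'$ is drawn from the conditional distribution of $\kappa$ given $Y'$. Finally, $U_j$ consists of $t$ independent samples from $\kappa'$. Given $\kappa$, the chains are taken independent of each other and of $\eta$. Put $G_j:=f_t(U_j)$.

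Each of the pairs $(\kappa,Y')$, $(\kappa',Y')$, $(\kappa',U_j)$ is distributed as $(\kappa,Y_{\le t})$. Passing from $F(\kappa)$ to $G_j$ through $f_t(Y')$ and $F(\kappa')$, we obtain
\begin{equation}\label{approx}
\|F-G_j\|\le3d_{t_j}.
\end{equation}
Next, $(Y',U_j)$ is distributed as $Y_{\le2t}$, whose two halves are conditionally independent given $\kappa$. Therefore
$$
I(\kappa;U_j)\le I(Y';U_j)=2I_t-I_{2t}=:R_j.
$$
These numbers telescope:
\begin{equation}\label{budget}
\sum_{j=0}^J2^{-j}R_j=2\sum_{j=0}^J\Bigl(\frac{I_{2^j}}{2^j}-\frac{I_{2^{j+1}}}{2^{j+1}}\Bigr)\le2L.
\end{equation}

Put $t_{-1}:=0$, $R_{-1}:=0$, $G_{-1}:=\E F$, and let $U_{-1}$ be constant. Then \eqref{approx} holds for $j=-1$ too, and $\E\langle\eta,G_{-1}\rangle=0$. By conditional independence, $I(\eta;U_{j-1},U_j)\le R_{j-1}+R_j$. Hence \eqref{signs} and \eqref{approx} give
$$
\frac1n\E\langle\eta,G_j-G_{j-1}\rangle\le6d_{t_{j-1}}\Bigl(\frac{2(R_{j-1}+R_j)}n\Bigr)^{1/2}.
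$$
Monotonicity of $d_t$ yields $\sum_{j=0}^J2^jd_{t_{j-1}}^2\le4B$. By the Cauchy--Schwarz inequality and \eqref{budget}, the increments contribute at most $C(LB/n)^{1/2}$ in total. The remainder satisfies
$$
\frac1n\E\langle\eta,F-G_J\rangle\le3d_{2^J}\le3(2B/n)^{1/2}.\qedhere
$$
\end{proof}

The second lemma shows that for a maximum of $q$ linear forms the cost $\log q$ is paid only once over all scales. The idea of tracking the information about the maximizer is borrowed from Russo and Van Roy \cite{RVR}.

\begin{Lemma}\label{var}
For every fixed $v\in\Omega$ and every random measure $\kappa$,
$$
\sum_{t=0}^{n-1}\E\Var\bigl(h_\kappa(v)\mid\cF_t\bigr)\le C\Bigl(\bigl(\E a_\kappa(v)^2\bigr)^{1/2}+\frac1n\Bigr)\log(qn).
$$
\end{Lemma}

\begin{proof}
Let $x^*$ be the least label attaining the minimum in the definition of $a_\kappa(v)$. Put
$$
h:=\lceil nh_\kappa(v)\rceil/n,\qquad a:=\lceil na_\kappa(v)\rceil/n,\qquad\theta:=(x^*,h,a).
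$$
Then $|h|\le a$, and $\theta$ takes at most $N:=q(2n+1)(n+1)$ values. Rounding changes each conditional standard deviation by at most $1/n$. So it is enough to show that
\begin{equation}\label{goal}
\sum_{t<n}\E\Var(h\mid\cF_t)\le\frac1n+C(\E a^2)^{1/2}\log N.
\end{equation}

Let $P_t$ be the distribution of $Y_{t+1}$ given $\cF_t$. Let $P_t^\theta=\E[\kappa\mid\cF_t,\theta]$ be its distribution given $\cF_t$ and $\theta$, and put $K_t(\theta):=D(P_t^\theta\|P_t)$. Fix $Y_{\le t}$ and two values $\theta=(x,h,a)$, $\theta'=(x',h',a')$ of positive conditional probability, with $h\ge h'$. The function $w:=w_{v,x}$ satisfies
$$
P_t^\theta(w)\ge h-1/n,\qquad P_t^{\theta'}(w)\le h',\qquad P_t^\theta(w^2)\le a.
$$
Let $H:=H(P_t^\theta,P_t^{\theta'})$. From $|p-p'|\le2\sqrt p\,|\sqrt p-\sqrt{p'}|+|\sqrt p-\sqrt{p'}|^2$ and the Cauchy--Schwarz inequality we get
$$
h-h'\le1/n+2\sqrt a\,H+H^2.
$$
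We also have $h-h'\le a+a'$, and $\min\{H^2,a+a'\}\le H\sqrt{a+a'}$. Thus $h-h'\le1/n+3H\sqrt{a+a'}$. The triangle inequality for $H$ and \eqref{pinsker} now give
$$
(h-h')^2\le2n^{-2}+36(a+a')\bigl(K_t(\theta)+K_t(\theta')\bigr).
$$
This inequality is symmetric in $\theta,\theta'$. We average it over conditionally independent $\theta,\theta'$. With $\E_t:=\E[\,\cdot\mid\cF_t]$, this gives
\begin{equation}\label{twoterms}
\Var(h\mid\cF_t)\le n^{-2}+36\,\E_t[aK_t(\theta)]+36\,\E_t[a]\,\E_t[K_t(\theta)].
\end{equation}

Let $p(\theta)$ be the probability of the value $\theta$. By the chain rule, $\E[\sum_{t<n}K_t(\theta)\mid\theta]$ is the relative entropy of the conditional distribution of $Y_{\le n}$ given $\theta$ with respect to the unconditional one. It is therefore at most $\log(1/p(\theta))$. Since $\bbP(\log(1/p(\theta))>\log N+u)\le e^{-u}$, we obtain
$$
\sum_{t<n}\E[aK_t(\theta)]\le\E\bigl[a\log(1/p(\theta))\bigr]\le C(\E a^2)^{1/2}\log N.
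$$

For the last term in \eqref{twoterms}, note that $k_t:=\E_t[K_t(\theta)]$ is the mutual information of $\theta$ and $Y_{t+1}$ under the conditional distribution given $\cF_t$. By the chain rule, $\E_t\sum_{t\le u<n}k_u\le\log N$. Put $A_t:=\max_{u\le t}\E_u[a]$ and $A_{-1}:=0$. Summation by parts and Doob's maximal inequality give
\begin{align*}
\E\sum_{t<n}\E_t[a]\,k_t&\le\E\sum_{t<n}(A_t-A_{t-1})\sum_{t\le u<n}k_u\\
&\le\E A_{n-1}\log N\le2(\E a^2)^{1/2}\log N.
\end{align*}
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{G2}]
We symmetrize as in \cite{SZ}. Take points $V'_i$ with distribution $\mu$ and symmetric signs $\eta_i$, independent of each other and of $(V,\kappa)$. Put $(u_i^+,u_i^-):=(V_i,V'_i)$ if $\eta_i=1$, and $(u_i^+,u_i^-):=(V'_i,V_i)$ otherwise. Then $\eta$ is independent of $u=(u_i^\pm)$, and
$$
\E(\mu_n-\mu)(h_\kappa)=\frac1n\E\sum_i\eta_iF_i,\qquad F_i:=h_\kappa(u_i^+)-h_\kappa(u_i^-).
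$$
We apply Lemmas \ref{chain} and \ref{var} conditionally on $u$. They bound the conditional expectation by $C\bigl((L(u)+1)A(u)\log(qn)/n\bigr)^{1/2}$, where
$$
L(u):=\E[D(\kappa\|\rho)\mid u],\qquad A(u):=\frac1n+\frac1n\sum_{i,\pm}\bigl(\E[a_\kappa(u_i^\pm)^2\mid u]\bigr)^{1/2}.
$$
We have $\E L(u)\le L$ and $\E A(u)\le1/n+\bigl(2\E(\mu_n+\mu)(a_\kappa^2)\bigr)^{1/2}\le3\alpha$. The Cauchy--Schwarz inequality in $u$ finishes the proof.
\end{proof}

\section{Sampling of dense constraint satisfaction problems}
\label{csp}

\subsection{Preliminaries}

We use the notation of Definition \ref{kernel}. Averaging a kernel over the permutations of its arguments changes neither $Q_W(\nu)$ nor $Q_W(\xi,x)$. So we assume that all kernels are symmetric. Let $\rho_0$ be the product of $\mu$ and the uniform measure on $[q]$. A probability measure $\nu$ on $\cZ$ with marginal $\mu'$ on $\Omega$ satisfies
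\begin{equation}\label{marg}
D(\mu'\|\mu)\le D(\nu\|\rho_0)\le D(\mu'\|\mu)+\log q.
\end{equation}
All our upper bounds are trivial for $m<4r$, so in their proofs we assume that $m\ge4r$.

Let $\xi^1,\dots,\xi^m$ be independent with distribution $\mu$, and let $x=x(\xi)\in[q]^m$ be any labelling that depends on the whole sample. List the pairs $(\xi^i,x_i)$ in an independent uniformly random order as $Z_1,\dots,Z_m$. This sequence is exchangeable, and its $\Omega$-components are independent with distribution $\mu$.

The next lemma is the smoothing stage. It is a variant of the conditioning argument behind correlation rounding \cite{RT} and information-theoretic de Finetti theorems \cite{BH}.

\begin{Lemma}\label{smooth}
There is an integer $t\in[m/4,m/2]$ with the following property. Let $\tilde\nu$ and $\tilde P$ be the conditional distributions of $Z_{t+1}$ and of $(Z_{t+1},\dots,Z_{t+r})$ given $Z_{\le t}$. Then
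$$
\E D(\tilde\nu\|\rho_0)\le2\log q,\qquad\E\|\tilde P-\tilde\nu^{\otimes r}\|_1\le6r\Bigl(\frac{\log q}m\Bigr)^{1/2}.
$$
\end{Lemma}

\begin{proof}
For $0\le t<m$ let $b_t$ be the corresponding value of $\E D(\tilde\nu\|\rho_0)$, that is,
$$
b_t=\E\log(1/\rho_0(Z_1))-\Ent(Z_{t+1}\mid Z_{\le t}).
$$
By exchangeability, $0\le b_0\le b_1\le\dots\le b_{m-1}$. The sum of these numbers is the relative entropy of the distribution of $Z_{\le m}$ with respect to $\rho_0^{\otimes m}$. It is at most $m\log q$, because the two measures have the same marginal on $\Omega^m$. Hence $b_t\le m\log q/(m-t)$, which gives the first claim for every $t\le m/2$.

By exchangeability and the chain rule,
$$
\E D(\tilde P\|\tilde\nu^{\otimes r})=\sum_{j=0}^{r-1}(b_{t+j}-b_t).
$$
Sum this over the integers $t\in[m/4,m/2]$, of which there are at least $m/8$. All indices that occur are at most $3m/4$, so the total is at most $\sum_{j<r}4j\log q\le2r^2\log q$. One of the summands is thus at most $16r^2\log q/m$. Now apply \eqref{pinsker}.
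\end{proof}

Fix this $t$ and put $n:=m-t\ge m/2$. Let $\tilde\mu$ be the marginal of $\tilde\nu$ on $\Omega$. Let $\mu_n$ be the empirical measure of the $\Omega$-components of $Z_{t+1},\dots,Z_m$. If a random function $f$ on $\Omega$ is determined by $Z_{\le t}$, then exchangeability gives
\begin{equation}\label{transfer}
\E\tilde\mu(f)=\E\mu_n(f).
\end{equation}
This identity lets us apply Section \ref{gub} to $\tilde\mu$.

To obtain the exponent $5/4$ we need one more lemma.

\begin{Lemma}\label{infl}
Let $W^*(z_1,\dots,z_{2r})$ be the average of a symmetric kernel $W$ over the $r$-element subsets of the $2r$ arguments. If $z_0,\dots,z_{2r}$ are independent and identically distributed, then
$$
\E\bigl(W^*(z_0,z_2,\dots,z_{2r})-W^*(z_1,z_2,\dots,z_{2r})\bigr)^2\le1/r.
$$
\end{Lemma}

\begin{proof}
Write Hoeffding's orthogonal decomposition $W=\sum_{S\subset[r]}f_{|S|}(z_S)$. Here $f_k$, $k\ge1$, is symmetric and has mean zero in each variable, and $\sum_k\binom rk\E f_k^2=\E W^2\le1$. Then
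$$
W^*=\sum_{S\subset[2r],\,|S|\le r}c_{|S|}f_{|S|}(z_S),\qquad c_k:=\binom rk\Big/\binom{2r}k\le2^{-k}.
$$
Only the sets containing $1$ contribute to the expectation in the lemma. It equals
$$
2\sum_k\frac k{2r}\binom{2r}kc_k^2\,\E f_k^2=\frac1r\sum_kkc_k\binom rk\E f_k^2\le\frac1r.\qedhere
$$
\end{proof}

\subsection{Upper bounds for the sample complexity}

\begin{proof}[Proof of Theorem \ref{many}]
Let $x(\xi)$ attain the outer maximum, and apply Lemma \ref{smooth}. We compare the labelled sample with $\tilde\nu$, and then $\tilde\nu$ with a strategy.

Write $Q_j:=Q_{W_j}(\xi,x)$. Let $A_j$ and $B_j$ be the same averages formed from $Z_{\le t}$ and from $Z_{t+1},\dots,Z_m$, respectively. Given $\xi$, both have mean $Q_j$ and change by at most $4r/m$ under a transposition. By Lemma \ref{perm},
$$
\E\max_j\bigl(|A_j-Q_j|+|B_j-Q_j|\bigr)\le Cr\bigl(\log(2M)/m\bigr)^{1/2}.
$$
Since $\tilde P(W_j)=\E[B_j\mid Z_{\le t}]$, we have
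$$
|Q_j-\tilde P(W_j)|\le|Q_j-A_j|+\E\bigl[|A_j-B_j|\bigm|Z_{\le t}\bigr].
$$
Together with Lemma \ref{smooth}, this gives
\begin{equation}\label{stage1}
\E\max_j|Q_j-Q_{W_j}(\tilde\nu)|\le Cr\bigl(\log(qM)/m\bigr)^{1/2}.
\end{equation}

Now take $\cY:=\{\pm1\}\times[M]\times\cZ^{r-1}$. Let $\rho$ be the product of the two uniform measures and $\rho_0^{\otimes(r-1)}$. For $z\in\cZ$ put $w_z(s,j,y):=sW_j(z,y)$ and $g_\kappa(z):=\kappa(w_z)$. For a given $\tilde\nu$, let $\cK$ be the convex hull of the measures
$$
\delta_s\otimes\delta_j\otimes\tilde\nu^{\otimes k}\otimes\nu^{\otimes(r-1-k)},\qquad s=\pm1,\ \ j\le M,\ \ 0\le k<r,\ \ \nu\in\cS(\mu).
$$
Both $\cK$ and $\cS(\mu)$ are compact and convex. The minimax theorem gives
$$
\Delta:=\min_{\nu\in\cS(\mu)}\max_{\kappa\in\cK}(\tilde\nu-\nu)(g_\kappa)
=\max_{\kappa\in\cK}\bigl[\tilde\nu(g_\kappa)-\mu(h_\kappa)\bigr]
\le\max_{\kappa\in\cK}(\tilde\mu-\mu)(h_\kappa).
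$$
Choose a maximizer $\kappa$ on the right as a function of $Z_{\le t}$. By convexity, \eqref{marg} and Lemma \ref{smooth},
$$
\E D(\kappa\|\rho)\le L:=\log(2M)+3r\log q.
$$
So \eqref{transfer} and Theorem \ref{G1} give $\E\Delta\le4(qL/n)^{1/2}$.

Let $\nu$ attain the minimum in the definition of $\Delta$. Replace the $r$ factors of $\tilde\nu^{\otimes r}$ by $\nu$ one at a time. Each step changes the integral of every $W_j$ by at most $\Delta$ in absolute value. Hence $\max_j|Q_{W_j}(\tilde\nu)-Q_{W_j}(\nu)|\le r\Delta$. Combining this with \eqref{stage1} proves the theorem.
\end{proof}

For a single kernel we can use the second general bound.

\begin{Theorem}\label{one}
For every kernel $W$ and independent points $\xi^1,\dots,\xi^m$ with distribution $\mu$,
$$
\E\max_xQ_W(\xi,x)-\max_{\nu\in\cS(\mu)}Q_W(\nu)\le Cr^{5/4}\Bigl(\frac{\log q\,\log(qm)}m\Bigr)^{1/2}.
$$
\end{Theorem}

\begin{proof}
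Let $x(\xi)$ be an optimal labelling, and apply Lemma \ref{smooth}. For $\tau\in[0,1]$ put
$$
\mu^\tau:=(1-\tau)\mu+\tau\tilde\mu,\qquad G(\tau):=\max_bQ_W(\mu^\tau\otimes b).
$$
Here $b=b(x\mid v)$ runs over the conditional distributions of a label, and $(\mu^\tau\otimes b)(v,x):=\mu^\tau(v)b(x\mid v)$. Then $G(0)=\max_{\cS(\mu)}Q_W$ and $G(1)\ge Q_W(\tilde\nu)$. Since $\E Q_W(\xi,x)=\E\tilde P(W)$, Lemma \ref{smooth} reduces our task to estimating $\E[G(1)-G(0)]$.

Take $\cY:=\cZ^{2r}$, $\rho:=\rho_0^{\otimes2r}$, and, with $W^*$ from Lemma \ref{infl},
$$
w_z(y):=W^*(z,y_2,\dots,y_{2r})-W^*(y_1,y_2,\dots,y_{2r}),\qquad z\in\cZ.
$$
We have $Q_W(\nu)=\nu^{\otimes2r}(W^*)$ for every probability measure $\nu$. So the derivative of $Q_W$ at $\nu$ in the direction of a signed measure $\delta$ of total mass zero is
\begin{equation}\label{deriv}
2r\sum_z\delta(z)\,\nu^{\otimes2r}(w_z).
\end{equation}

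Let $0<\tau<1$. Choose a maximizer $b_\tau$ as a function of $Z_{\le t}$, and put $\nu_\tau:=\mu^\tau\otimes b_\tau$ and $\kappa_\tau:=\nu_\tau^{\otimes2r}$. The measure $\mu^\tau$ has full support. By \eqref{deriv} and optimality, for every $v$ the distribution $b_\tau(\cdot\mid v)$ is supported on the labels $x$ with $\kappa_\tau(w_{v,x})=h_{\kappa_\tau}(v)$.

The function $G$ is Lipschitz. The difference $G(s)-Q_W(\mu^s\otimes b_\tau)$ is nonnegative and vanishes at $s=\tau$. Therefore, whenever $G$ is differentiable at $\tau$,
\begin{equation}\label{envelope}
G'(\tau)=2r(\tilde\mu-\mu)(h_{\kappa_\tau}).
\end{equation}

We check the assumptions of Theorem \ref{G2}. By \eqref{marg} and convexity, $D(\nu_\tau\|\rho_0)\le D(\tilde\nu\|\rho_0)+\log q$. Hence $\E D(\kappa_\tau\|\rho)\le6r\log q$. By the support property of $b_\tau$ and Lemma \ref{infl},
$$
\mu^\tau(a_{\kappa_\tau}^2)\le\sum_z\nu_\tau(z)\,\kappa_\tau(w_z^2)\le1/r.
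$$
Since $\tilde\mu+\mu\le\mu^\tau/(\tau(1-\tau))$, identity \eqref{transfer} allows us to take $\alpha=(r\tau(1-\tau))^{-1/2}\ge1/n$. Theorem \ref{G2}, \eqref{transfer} and \eqref{envelope} now give, for almost every $\tau$,
$$
\E G'(\tau)\le Cr^{5/4}\bigl(\tau(1-\tau)\bigr)^{-1/4}\Bigl(\frac{\log q\,\log(qm)}m\Bigr)^{1/2}.
$$
Integration over $\tau$ completes the proof.
\end{proof}

It remains to return to sampling without replacement.

\begin{proof}[Proof of \eqref{up1} and \eqref{up2}]
We may assume that $m\ge r^2$. Given an instance $\Gamma$, let $\mu$ be uniform on $\Omega$. Let $W$ be the kernel given by the constraints on tuples of distinct variables and equal to zero on all other tuples. Let $p\ge1/2$ be the probability that $r$ independent uniform variables are distinct. Drawing the label of each variable independently according to a strategy $\nu$, we see that $Q_W(\nu)\le p\val(\Gamma,\Omega)$.

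Let $e_k:=\E\val(\Gamma,S)$ for a random set $S$ of size $k$. Condition on the partition of $[m]$ into the classes on which $\xi^i$ is constant. Suppose that there are $k$ classes, and let $\varphi$ be the proportion of $r$-tuples of distinct indices that lie in $r$ different classes. Then $\E\varphi=p$, and $\varphi=0$ if $k<r$. The set $S$ of sampled variables is a uniform $k$-element set, and it is matched with the classes uniformly at random. Using an optimal assignment on $S$, we find that the conditional expectation of $\max_xQ_W(\xi,x)$ is at least $\varphi e_k\ge\varphi e_m$. Consequently,
$$
p\bigl(e_m-\val(\Gamma,\Omega)\bigr)\le\E\max_xQ_W(\xi,x)-\max_{\nu\in\cS(\mu)}Q_W(\nu).
$$
Now \eqref{up1} follows from Theorem \ref{many} with $M=1$, and \eqref{up2} follows from Theorem \ref{one}.
\end{proof}

\subsection{The lower bound for the sample complexity}

In our example the labels encode a table of about $r^{3/2}\log^2q$ bits, which can be fitted to the fluctuations of the sample. The consistency test is modelled on the square-root Merlin--Arthur protocols of \cite{AW} and \cite{CCM}.

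\begin{proof}[Proof of \eqref{low}]
Put $\ell:=\lfloor\log_2q\rfloor$, $K:=\lceil r^{3/2}\rceil$ and $N:=K\ell^2$. By means of a fixed surjection we regard labels as vectors in $\mathbb F_2^\ell$. Let $\mu$ be uniform on
$$
\Omega:=\{\mathrm A,\mathrm B\}\times[K]\times[\ell]\times[\ell]\times\mathbb F_2\times\mathbb F_2^\ell.
$$
A point has a type ($\mathrm A$ or $\mathrm B$), a block $k$, indices $i,j$, a bit $b$ and a vector $u$. We call $(k,i,j)$ its cell.

The {\it reward} of a point with label $x$ is $(-1)^{b+x_j}$ for type $\mathrm B$ and $(-1)^b$ for type $\mathrm A$. Consider a point of type $\mathrm B$ with first index $i$ and label $x$, and a point of type $\mathrm A$ with vector $u'$ and label $x'$. They {\it conflict} if they lie in the same block and $\langle x,u'\rangle\ne x'_i$. For an $r$-tuple of labelled points, let $X$ be the number of conflicting pairs and let $\Sigma$ be the total reward. Define
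$$
W:=\frac12\mathbf 1_{\{X=0\}}+\frac{1+\sin(\Sigma/\sqrt r)}{256}.
$$
If the rewards are independent with mean $R$, then the mean of $\sin(\Sigma/\sqrt r)$ is
$$
F(R):=\operatorname{Im}\bigl(\cos r^{-1/2}+\mathrm iR\sin r^{-1/2}\bigr)^r.
$$
We have $F(0)=0$ and $F'(0)\ge\sqrt r/4$. On $[-1,1]$ we have $|F|\le1$, $|F'|\le\sqrt r$ and $|F''|\le r$.

{\it The value of a strategy.} Fix a strategy $\nu$ with mean reward $R$. Let $R_\omega$ be the mean reward of the points of type $\mathrm B$ in the cell $\omega$. Then $R=\frac1{2N}\sum_\omega R_\omega$. Let $x^0,x^1$ be independent labels of such points, conditioned on $b=0$ and on $b=1$. Then $|R_\omega|\le\bbP(x^0\ne x^1)$.

If $x^0\ne x^1$, then a random point of type $\mathrm A$ in the same block has $\langle x^0,u'\rangle\ne\langle x^1,u'\rangle$ with probability $1/2$. In that case it conflicts with one of the two labels, whatever its own label is. So a point of type $\mathrm B$ in $\omega$ conflicts with a point of type $\mathrm A$ in its block with probability at least $|R_\omega|/4$. Under $\nu^{\otimes r}$, therefore,
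$$
\E X\ge r(r-1)\cdot\frac1{4K}\cdot\frac{|R|}2\ge\frac{\sqrt r\,|R|}{32}.
$$
A fixed labelled point conflicts with a random one with probability at most $1/K$. Hence $\E X^2\le\E X\,(1+2r/K+\E X)\le\E X\,(3+\E X)$, and
$$
\bbP(X>0)\ge\frac{\E X}{3+\E X}\ge\frac{\min\{1,\sqrt r\,|R|\}}{128}\ge\frac{|F(R)|}{128}.
$$
It follows that $Q_W(\nu)\le Q_0:=\frac12+\frac1{256}$.

{\it The value of the sample.} Let $m\ge m_0:=52^2rN$. Let $S_\omega$ be the sum of $(-1)^b$ over the sample points of type $\mathrm B$ in the cell $\omega$. Let $S_{\mathrm A}$ be the same sum over all sample points of type $\mathrm A$. Choose $\ell\times\ell$ matrices $M^k$ over $\mathbb F_2$ with $(-1)^{M^k_{ij}}S_{(k,i,j)}\ge0$. Label a point of type $\mathrm B$ by the $i$-th row of $M^k$, and a point of type $\mathrm A$ by $M^ku$. This labelling $x$ has no conflicts, and its mean reward is
$$
\hat R=\frac1m\Bigl(\sum_\omega|S_\omega|+S_{\mathrm A}\Bigr).
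$$
We have $\sigma^2:=\E S_\omega^2=m/(2N)\ge1/2$ and $\E S_\omega^4\le\sigma^2+3\sigma^4\le5\sigma^4$. By H\"older's inequality, $\E|S_\omega|\ge\sigma/\sqrt5$. Thus $\E\hat R\ge(N/(10m))^{1/2}$. The Cauchy--Schwarz inequality gives $\E\hat R^2\le(N+1)/m$.

The average of $\sin(\Sigma/\sqrt r)$ over all $r$-tuples of indices is $F(\hat R)$. Restricting it to distinct indices changes it by at most $r^2/m\le rN/m$. By Taylor's formula,
$$
256\bigl(\E Q_W(\xi,x)-Q_0\bigr)\ge\frac1{13}\Bigl(\frac{rN}m\Bigr)^{1/2}-\frac{2rN}m\ge\frac1{26}\Bigl(\frac{rN}m\Bigr)^{1/2}.
$$

{\it Passage to instances.} Replace each point of $\Omega$ by $s$ variables and use $W$ as the constraints. An assignment defines a strategy, so as $s\to\infty$ the value of this instance is at most $Q_0+o(1)$. The points underlying $m$ distinct random variables converge in distribution to independent ones. Hence $er_m(r,q)\ge c(rN/m)^{1/2}$ for $m\ge m_0$. For smaller $m$ we use monotonicity. Since $rN\asymp r^{5/2}\log^2q$, this proves \eqref{low}.
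\end{proof}

\subsection{Query complexity}

\begin{proof}[Proof of Theorem \ref{query}]
By \eqref{up1} and Lemma \ref{perm}, a random set $S$ of $m=C(r,q)\e^{-2}$ variables satisfies $|\val(\Gamma,S)-\val(\Gamma,\Omega)|\le\e/2$ with probability at least $5/6$. If $|\Omega|<m$, take $S=\Omega$. Query $C\e^{-2}m\log q$ independent random tuples of distinct variables from $S$. By Hoeffding's inequality and a union bound, with probability at least $5/6$ they give the values of all assignments on $S$ within $\e/2$. This proves the upper bound.

For the lower bounds, encode a graph by $A_e=-1$ for edges $e$ and $A_e=1$ for other pairs. Under $\bbP_0$ the $A_e$ are independent symmetric signs. Under $\bbP_\delta$ we first choose independent symmetric signs $\sigma_v$, and then independent $A_e$ with means $\delta\sigma_e$, where $\sigma_{uv}:=\sigma_u\sigma_v$. As the number of vertices grows, with high probability the value is $1/4+o(1)$ under $\bbP_0$ and at least $(1+\delta)/4-o(1)$ under $\bbP_\delta$.

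Take $\delta=10\e$, and suppose that an algorithm succeeds with at most $T\ge2$ queries. Fixing its random choices, we get a decision tree, without repeated queries, whose transcripts under $\bbP_0$ and $\bbP_\delta$ are at total variation distance at least $1/4$. Its likelihood ratio is
$$
\Lambda:=\E_\sigma\prod_{e\text{ queried}}(1+\delta A_e\sigma_e),
$$
and so $\E_0\Lambda^2\ge5/4$. For $0\le\delta\le1$, let $Z(\delta)$ be the maximum of $\log\E_0\Lambda^2$ over all trees of depth at most $T$. By Jensen's inequality, $0\le Z(\delta)\le T\log(1+\delta^2)\le T$.

Write an independent copy of $\sigma$ as $\sigma\tau$, and put $\delta':=2\delta/(1+\delta^2)\le1$. Then
$$
(1+\delta A_e\sigma_e)(1+\delta A_e\sigma_e\tau_e)=(1+\delta^2\tau_e)\bigl(1+\delta'A_e\sigma_e\mathbf 1_{\{\tau_e=1\}}\bigr).
$$
Therefore
\begin{equation}\label{second}
\E_0\Lambda^2\le\E_\tau\E_0\bigl[\Lambda_\tau e^{\delta^2X}\bigr],
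\end{equation}
where
$$
X:=\sum_{e\text{ queried}}\tau_e,\qquad
\Lambda_\tau:=\E_\sigma\prod_{e\text{ queried},\ \tau_e=1}(1+\delta'A_e\sigma_e).
$$
For fixed $A$, the variable $X$ is a Rademacher chaos of order two with variance at most $T$. Hence $\E_\tau\exp(|X|/(C_0\sqrt T))\le e$ with an absolute constant $C_0$; see \cite[Section 3.2]{LT}. Put $a:=2C_0\delta^2\sqrt T$ and suppose that $a\le1$.

Fix $\tau$ and the values $A_e$ on the pairs with $\tau_e=-1$. Then $\Lambda_\tau$ is the likelihood ratio, with parameter $\delta'$, of a tree of depth at most $T$. So $\E_0\Lambda_\tau=1$ and $\E_0\Lambda_\tau^2\le e^{Z(\delta')}$.

If the queries are non-adaptive, then $X$ does not depend on $A$, and \eqref{second} gives $5/4\le e^{a/2}$. Thus $a\ge c$ in any case, that is, $T\ge c\e^{-4}$.

In general, interpolation gives $\E_0\Lambda_\tau^{1+a}\le e^{aZ(\delta')}$. Apply H\"older's inequality to \eqref{second} with exponents $1+a$ and $(1+a)/a$. Since $\delta^2(1+a)/a\le1/(C_0\sqrt T)$, we obtain
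$$
Z(\delta)\le a\bigl(1+Z(\delta')\bigr).
$$
Passing from $\delta$ to $\delta'$ multiplies $a$ by at most $4$. Let $J:=\lceil\sqrt{\log_2T}\,\rceil$. If $a\le4^{-J-2}$, then $J$ iterations give
$$
Z(\delta)\le\sum_{j\ge1}64^{-j}+T\prod_{j=1}^J4^{-j-2}\le\frac1{63}+\frac1{16}<\log\frac54,
$$
which is impossible. Hence $a>4^{-J-2}$, that is, $T\ge c\e^{-4}16^{-J}$. Either $T\ge\e^{-4}$ or $J\le C\sqrt{\log(1/\e)}$, and the theorem follows.
\end{proof}

\end{document}
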